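\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\bar q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hs}{\hat\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{The Sherrington-Kirkpatrick ground state\\ can be found in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since the early 1980s, the low-lying states of the Sherrington-Kirkpatrick (SK) model have been believed to be separated by barriers of height $o(N)$. We prove that in a mixed even $p$-spin model without external field, all near ground states are connected by single spin flips at energy cost $o(N)$ if and only if the model has no overlap gap. In that case, which includes the SK model, the exact ground state can be computed in time $e^{\eps N}$ for every $\eps>0$. We also prove that simulated annealing samples the SK Gibbs measure in total variation within the same time, at every positive temperature.
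\end{abstract}

\section{Introduction and main results}

The mixed even $p$-spin model without external field is the random function on $\Sigma_N=\{-1,+1\}^N$ given by
$$
H(\sigma)=\sum_{p}\frac{c_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p=1}^Ng_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
$$
The first sum runs over finitely many even $p\geq2$, the numbers $c_p$ are not all zero, and the couplings are independent standard Gaussian variables. We regard $H$ as a polynomial on $\R^N$ and put $h=H/N$. For vectors in $\R^N$ we write $\la a,b\ra=a\cdot b/N$ and $\|a\|^2=\la a,a\ra$. Then
$$
\E H(a)H(b)=N\xi(\la a,b\ra),\qquad \xi(t):=\sum_pc_p^2t^p.
$$
The Sherrington-Kirkpatrick (SK) model \cite{SK} is the case $\xi(t)=t^2/2$. The Gibbs measure at inverse temperature $\beta$ is $G_\beta(\sigma)=e^{\beta H(\sigma)}/Z_\beta$. A ground state is a maximizer of $H$ on $\Sigma_N$, and the sets of near ground states are
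$$
\cL(\eps)=\Bigl\{\sigma\in\Sigma_N:h(\sigma)\geq\max_{\Sigma_N}h-\eps\Bigr\}.
$$
An event holds \emph{with overwhelming probability} (w.o.p.) if it has probability at least $1-e^{-cN}$ for large $N$, where $c>0$ may depend on all parameters except $N$.

\smallskip

Let $\zeta=\xi''$ and $\beta\in(0,\infty]$. For a nondecreasing, right-continuous and integrable function $\gamma:[0,1)\to[0,\beta]$, let $\Phi_\gamma$ solve the Parisi PDE
$$
\partial_t\Phi_\gamma=-\frac{\zeta(t)}2\bigl(\partial_{xx}\Phi_\gamma+\gamma(t)(\partial_x\Phi_\gamma)^2\bigr),\qquad \Phi_\gamma(1,x)=\frac1\beta\log2\cosh\beta x.
$$
When $\beta=\infty$, the terminal condition is $|x|$, and $(\beta N)^{-1}\log Z_\beta$ stands for $\max_{\Sigma_N}h$.

\begin{theorem}[Parisi formula \cite{Par,Tal,AC17}]\label{pf}
For every $\eps>0$, w.o.p.\ $(\beta N)^{-1}\log Z_\beta$ is within $\eps$ of
$$
P_\beta:=\min_\gamma\Bigl(\Phi_\gamma(0,0)-\frac12\int_0^1t\zeta(t)\gamma(t)dt\Bigr).
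$$
\end{theorem}

Auffinger and Chen \cite{AC} proved that the minimizer is unique by writing $\Phi_\gamma$ as the value of a stochastic control problem; see \cite{CHL} for $\beta=\infty$. From now on $\gamma$ is this minimizer and $\Phi=\Phi_\gamma$. The optimal trajectory of the control problem solves
$$
dX_t=\zeta(t)\gamma(t)\partial_x\Phi(t,X_t)dt+\zeta(t)^{1/2}dW_t,\qquad X_0=0,
$$
where $W$ is a Brownian motion. We set $M_t=\partial_x\Phi(t,X_t)$ and $\Gamma(t)=\E M_t^2$. Minimality forces $\Gamma(t)=t$ on the support of $d\gamma$, by \cite[Theorem 5]{ACprop} and \cite[Proposition 3]{CHL}. For the SK model this support has recently been determined. It is an interval $[0,q_\beta]$ for $1<\beta<\infty$, by Lopatto \cite{Lop}, and it is $[0,1)$ for $\beta=\infty$, by H.-B. Chen \cite{HBC}; see also \cite{OAsupp}.

\smallskip

We are interested in what the minimizer says about the shape of the landscape and the cost of searching it. The model has an \emph{overlap gap} if there are $q\in(0,1)$ and $\delta>0$ such that, w.o.p., no two points of $\cL(\delta)$ have overlap $\la\sigma,\sigma'\ra$ in $[q-\delta,q+\delta]$. An overlap gap disconnects the near ground states and is a standard obstruction to algorithms \cite{CGPR,Gam}. In the other direction, following Subag's work on spherical models \cite{Sub}, Montanari \cite{Mon} and El Alaoui, Montanari and Sellke \cite{EMS} showed that if $\gamma$ is strictly increasing, then \emph{some} point of $\cL(\eps)$ can be found in polynomial time. See \cite{JSS,HCKO} for other approximation algorithms. These results leave open whether the points so found lie in the same valley as the ground state, and we know of no earlier subexponential bound for computing the ground state itself. Our first result shows that the overlap gap is the only obstruction to connectivity. A \emph{path} in $\Sigma_N$ flips one spin at each step.

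\begin{theorem}\label{main}
Let $\beta=\infty$. For any $\xi$ as above, the following are equivalent.
\begin{itemize}
\item[$(i)$] The model has no overlap gap.
\item[$(ii)$] $\Gamma(t)=t$ for all $t\in[0,1)$.
\item[$(iii)$] For every $\eps>0$ there is $\eta>0$ such that, w.o.p., any two points of $\cL(\eta)$ are joined by a path in $\cL(\eps)$.
\end{itemize}
These statements hold for the SK model.
\end{theorem}

\begin{corollary}\label{alg}
Consider the SK model, or any model above that has no overlap gap. For every $\eps>0$ there are $\eta>0$ and a randomized algorithm that reads the couplings, performs $O(e^{\eps N})$ operations on real numbers, and w.o.p.\ lists $\cL(\eta)$. In particular, it finds the exact ground states.
\end{corollary}

Our second result is the counterpart at positive temperature. Let $K_\beta$ be the kernel of the lazy Glauber dynamics: with probability $1/2$ it does nothing, and otherwise it resamples a uniformly chosen spin from its conditional law under $G_\beta$. For $A\subset\Sigma_N$, let $\partial A$ be the set of points of $A$ with a neighbor outside $A$.

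\begin{theorem}\label{pos}
Consider the SK model. For all $\beta_0<\infty$ and $\eps>0$ there is $c>0$ such that, w.o.p., the following hold for all $\beta\in[0,\beta_0]$ and all integers $n\geq e^{\eps N}$.
\begin{itemize}
\item[$(i)$] If $G_\beta(A)\geq e^{-cN}$ and $G_\beta(A^c)\geq e^{-cN}$, then $G_\beta(\partial A)\geq e^{-\eps N}$.
\item[$(ii)$] $\sum_\sigma G_\beta(\sigma)\|K_\beta^n(\sigma,\cdot)-G_\beta\|_{\rm TV}\leq e^{-cN}$.
\item[$(iii)$] Start from a uniform point of $\Sigma_N$ and, for $k=1,\ldots,N$ in turn, make $n$ steps of $K_{k\beta/N}$. The law of the result is within $e^{-cN}$ of $G_\beta$ in total variation.
\end{itemize}
\end{theorem}

Subextensive barriers in the SK model were proposed by Mackenzie and Young \cite{MY} on the basis of simulations. Sellke \cite{Sel} proved that for large $\beta$ the mixing time from the worst starting point is exponential, so an exceptional set of starting points cannot be avoided in $(ii)$. The closest earlier result is \cite{OAup}. It states that for fixed $\beta>1$, the dynamics started from a Gibbs sample comes within $1/4$ of equilibrium by time $\exp(N^{1-a})$, for an explicit $a>0$, with probability tending to one. A stretched exponential lower bound is in \cite{OAlow}. The time bound of \cite{OAup} is better than ours, since we obtain no rate for $\eps$. What is new in Theorem \ref{pos} is that the exceptional set is exponentially small, uniformly in the temperature, so that the dynamics can reach equilibrium without being given an equilibrium sample. Polynomial-time samplers are known for $\beta<1$ \cite{DHMR,LSS}, while stable algorithms cannot sample when $\beta>1$ \cite{EMS2}.

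\smallskip

The reason that connectivity yields an algorithm is that near ground states are few. The following is a variant of a known argument for Gaussian fields; compare \cite{DEZ}.

\begin{proposition}\label{few}
For every $\kappa>0$ there is $\eps>0$ such that $|\cL(\eps)|\leq e^{\kappa N}$ w.o.p.
\end{proposition}

\begin{proof}
If $|\cL(\eps)|>e^{\kappa N}$, then $\cL(\eps)$ contains $e^{\kappa N/2}$ points whose overlaps are at most $1-\delta(\kappa)$ in absolute value. Let $h'$ be an independent copy of $h$, with expectation $\E'$. Sudakov's inequality gives $\E'\max_{\cL(\eps)}h'\geq a$ for some $a=a(\kappa)>0$. Hence $\E'\max(h+\lambda h')\geq\max h-\eps+\lambda a$ for $\lambda>0$. The left side concentrates around $(1+\lambda^2)^{1/2}\E\max h$. Outside an event of exponentially small probability we get $\lambda a\leq2\eps+\lambda^2P_\infty/2$. This is false for $\lambda=a/P_\infty$ and $\eps<a^2/(4P_\infty)$.
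\end{proof}

So one can find a single near ground state and then explore its whole connected component. The difficulty is to show that this component contains \emph{every} point of $\cL(\eta)$. We do this in two steps. First, we join every near ground state to the origin through near maximizers of a TAP free energy on $[-1,1]^N$. For this we apply Guerra's sum rule to a small part of the disorder, on the set of supposed counterexamples. The remainder in the sum rule must nearly vanish, and this produces the missing curve. Second, we run a randomized Hessian ascent from each point of the curve, always with the same random input. Its endpoints trace a path of near ground states. At positive temperature the curve is prolonged by stochastic localization, and we also control the entropy of the endpoints.

\smallskip

Section \ref{sec2} collects facts about the Parisi PDE and the sum rule. Sections \ref{sec3} and \ref{sec4} carry out the two steps. Theorem \ref{main} and Corollary \ref{alg} are proved in Section \ref{sec5}, and Theorem \ref{pos} in Section \ref{sec6}.

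\section{The Parisi PDE and the sum rule}\label{sec2}

Until the end of Section \ref{sec4} we write $P=P_\beta$ and treat two cases together.
\begin{itemize}
\item[(Z)] $\beta=\infty$ and $\Gamma(t)=t$ on $[0,1)$. We put $\bq=1$ and $I=[0,1)$.
\item[(P)] $\xi(t)=t^2/2$ and $0<\beta<\infty$. We put $\bq=q_\beta<1$ if $\beta>1$, and $\bq=0$ if $\beta\leq1$, where $\gamma\equiv\beta$. For $t\geq\bq$ we have $\gamma(t)=\beta$ and $\Phi(t,x)=\beta^{-1}\log2\cosh\beta x+\beta(1-t)/2$. These formulas extend $\gamma,\Phi,X,M,\Gamma$ to $I=[0,\infty)$.
\end{itemize}
In both cases $\Gamma(t)=t$ on $[0,\bq)$. We always work on the event, which holds w.o.p., that $h$ and its first three derivatives are bounded with respect to $\|\cdot\|$ by a constant $C(\xi)$ on the ball $\{\|m\|\leq3\}$; see \cite{BSZ}. We also use freely the Gaussian concentration of functionals of $H$ that are Lipschitz in the supremum norm.

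\begin{proposition}\label{pde}
$(i)$ The function $\Phi(t,\cdot)$ is even, convex and $1$-Lipschitz. The function $\Phi(t,x)-|x|$ is bounded in $x$ and is continuous in $t$ for the supremum norm. For $T\in I$, the derivatives $\partial_x^j\Phi$, $1\leq j\leq3$, are bounded and continuous on $[0,T]\times\R$. Moreover,
$$
dM_t=\zeta(t)^{1/2}\partial_{xx}\Phi(t,X_t)dW_t,\qquad \Gamma'(t)=\zeta(t)\E\,\partial_{xx}\Phi(t,X_t)^2.
$$
$(ii)$ In case {\rm(P)}, both $\Gamma'(t)$ and $1-\Gamma(t)$ are at most $e^{-\beta^2(t-\bq)/2}$ for $t\geq\bq$.
\end{proposition}

\begin{proof}
For $(i)$ see \cite[Proposition 2 and Lemma 2]{AC} and, when $\beta=\infty$, \cite{CHL,EMS}. For $(ii)$ we use a log-concavity property that also appears in \cite{Lop}. By the formulas of Girsanov and It\^o, for $t\geq\bq$ and bounded $f$,
\begin{align*}
\E f(X_t)&=\E f(W_t)\exp\Bigl(\beta\Phi(t,W_t)-\int_{[0,\bq]}\Phi(s,W_s)d\gamma(s)\Bigr)\\
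&=e^{-\beta^2(t-\bq)/2}\,\E\int f(x+W_{t-\bq})\cosh\bigl(\beta(x+W_{t-\bq})\bigr)\varrho(dx).
\end{align*}
Here $\gamma(0-)=0$, and $\varrho$ is a measure that does not depend on $t$ and has $\int\cosh(\beta x)d\varrho=1$. It is even and, by Pr\'ekopa's theorem, log-concave. The choice $f(x)=\cosh^{-2}\beta x$ bounds $1-\Gamma(t)$. Next, $w\mapsto\int\cosh^{-3}(\beta(x+w))\varrho(dx)$ is even and log-concave, so it is largest at $w=0$. Thus $f(x)=\beta^2\cosh^{-4}\beta x$ gives $\Gamma'(t)\leq e^{-\beta^2(t-\bq)/2}\Gamma'(\bq)$. Finally, $\Gamma'(\bq)=\min(1,\beta^2)$.
\end{proof}

We recall the control problem. For a Lipschitz function $f$ on $\R^d$ and an integrable function $\tilde\gamma\geq0$ on $[0,\ell]$, let
\begin{equation}\label{control}
\cP_{\tilde\gamma}^\ell f=\sup_u\E\Bigl[f(X^u_\ell)-\frac12\int_0^\ell\zeta\tilde\gamma|u|^2dt\Bigr],\qquad X^u_t=\int_0^t\zeta\tilde\gamma u\,ds+\int_0^t\zeta^{1/2}dW.
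\end{equation}
The supremum is over bounded progressively measurable $u$, and one may require that the Euclidean norm $|u|$ be at most the Lipschitz constant of $f$. Hence $\cP^\ell_{\tilde\gamma}f$ is continuous in $\tilde\gamma\in L^1$. For step functions $\tilde\gamma$ it is computed by the usual recursion, \eqref{rec} below, so it is additive for sums of functions of distinct coordinates. The value $\Phi(q,x)$ is given by the same problem on $[q,r]$, started from $x$, with $\tilde\gamma=\gamma$ and $f=\Phi(r,\cdot)$; an optimal control is $\partial_x\Phi$ along the trajectory. See \cite{BD}, \cite[Theorem 3]{AC} and \cite[Theorem 5]{CHL}.

If $\beta=\infty$, then $X_1\neq0$ almost surely. Indeed, the control $u=M$ gives $\E|x+X_1|-\E|X_1|\leq\Phi(0,x)-\Phi(0,0)$, so the convex function on the left is differentiable at $0$. Consequently $M_t\to M_1:=\sgn X_1$ as $t\uparrow1$. For $t\in I\cup\{1\}$ and $a\in[-1,1]$, define
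$$
\Lambda(t,a)=\inf_x\bigl(\Phi(t,x)-ax\bigr).
$$
This function is continuous, $\Lambda(1,\pm1)=0$, and $\Phi(t,x)=\max_a(\Lambda(t,a)+ax)$. Neither this paragraph nor the next lemma uses the assumption on $\Gamma$.

\begin{lemma}\label{pert}
Let $r\in I\cup\{1\}$, let $f$ be continuous on $[-1,1]$, and let $\psi\geq0$ be bounded and measurable on $[0,r]$. Put $\varphi_\lambda(x)=\max_a(\Lambda(r,a)+\lambda f(a)+ax)$. As $\lambda\downarrow0$,
$$
\cP^r_{\gamma+\lambda\psi}\varphi_\lambda\leq\Phi(0,0)+\lambda\E f(M_r)+\frac\lambda2\int_0^r\zeta\psi\Gamma\,dt+o(\lambda).
$$
\end{lemma}

\begin{proof}
Let $a_\lambda(x)$ be a maximizer. Then $\varphi_\lambda(x)\leq\Phi(r,x)+\lambda f(a_\lambda(x))$, and $a_\lambda(x_\lambda)\to\partial_x\Phi(r,x)$ whenever $x_\lambda\to x$ and the derivative exists. Write $\tilde\gamma=\gamma+\lambda\psi$ and take a $\lambda^2$-optimal control with $|u|\leq1$. By It\^o's formula, its value is at most
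$$
\Phi(0,0)+\lambda\E f(a_\lambda(X_r^u))+\frac12\E\int_0^r\zeta\Bigl(\lambda\psi\,\partial_x\Phi(t,X^u_t)^2-\tilde\gamma\bigl(u_t-\partial_x\Phi(t,X^u_t)\bigr)^2\Bigr)dt.
$$
We may assume that $\E\int\zeta\tilde\gamma(u-\partial_x\Phi)^2dt=O(\lambda)$, since otherwise the claim is immediate. Gronwall's inequality then shows that $X^u\to X$ in probability, uniformly on compact subsets of $[0,r]\cap I$. As $\gamma$ is integrable, the convergence is uniform on $[0,r]$. The claim follows by bounded convergence.
\end{proof}

We need Guerra's interpolation \cite{Gue} together with its remainder. Let $\cA$ be a finite family of vectors $v\in\R^N$ with $\|v\|^2=\ell$; repetitions are allowed. Let $H'$ be a centered Gaussian process on $\cA$ with covariance $N\tilde\xi(\la v,v'\ra)$, where $\tilde\xi$ is a convex polynomial with $\tilde\xi'(0)=0$. Fix
$$
0=t_0\leq\cdots\leq t_n=\ell,\qquad 0=\gamma_0<\gamma_1\leq\cdots\leq\gamma_n\leq\gamma_{n+1}=\beta',
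$$
and let $\tilde\gamma=\gamma_j$ on $[t_{j-1},t_j)$. Let $z=z_1+\cdots+z_n$, where the $z_j$ are independent centered Gaussian vectors with covariance $(\tilde\xi'(t_j)-\tilde\xi'(t_{j-1}))\,{\rm Id}$, and let $\cF_j$ be generated by $H',z_1,\ldots,z_j$. Let $w(v)$ be real weights. They may depend affinely on a further independent Gaussian vector, which we then add to $\cF_n$. For $\theta\in[0,1]$ put
$$
\Theta(v)=w(v)+\sqrt\theta H'(v)+\sqrt{1-\theta}\,z\cdot v,
$$
\begin{equation}\label{rec}
F_n=\frac1{\beta'}\log\sum_ve^{\beta'\Theta(v)},\qquad F_{j-1}=\frac1{\gamma_j}\log\E\bigl[e^{\gamma_jF_j}\,\big|\,\cF_{j-1}\bigr],\qquad\phi(\theta)=\E F_0.
\end{equation}
The density $\exp(\beta'\Theta(v)-\sum_{j=0}^n(\gamma_{j+1}-\gamma_j)F_j)$ defines a joint law $Q_\theta$ for the Gaussian variables and a point $v\in\cA$. Under $Q_\theta$, let $v^j$ be a conditionally independent copy of $v$ given $\cF_j$.

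\begin{lemma}[Sum rule]\label{sum}
Let $\Delta(R,t)=\tilde\xi(R)-\tilde\xi(t)-\tilde\xi'(t)(R-t)\geq0$. Then
$$
\phi'(\theta)=-\frac N2\int_0^\ell t\tilde\xi''(t)\tilde\gamma(t)dt-\frac N2\sum_{j=0}^n(\gamma_{j+1}-\gamma_j)\E_{Q_\theta}\Delta(\la v,v^j\ra,t_j).
$$
\end{lemma}

\begin{proof}
We have $\phi'=\E_{Q_\theta}\partial_\theta\Theta(v)$. The logarithmic derivative of the density in a Gaussian coordinate $g$ that first appears in $\cF_i$ is $\beta'\partial_g\Theta(v)-\sum_{j\geq i}(\gamma_{j+1}-\gamma_j)\E_{Q_\theta}[\partial_g\Theta(v)|\cF_j]$. With $R_j=\la v,v^j\ra$, integration by parts gives
$$
\frac2N\phi'=\beta'\bigl(\tilde\xi(\ell)-\ell\tilde\xi'(\ell)\bigr)-\sum_{j=0}^n(\gamma_{j+1}-\gamma_j)\E_{Q_\theta}\bigl(\tilde\xi(R_j)-R_j\tilde\xi'(t_j)\bigr).
$$
Summation by parts finishes the proof.
\end{proof}

We call the inequality obtained by dropping the last sum in Lemma \ref{sum} \emph{Guerra's bound}. By approximation at fixed $N$, the resulting comparison of $\phi(1)$ with $\phi(0)$ holds for all nondecreasing integrable $\tilde\gamma$ with $0\leq\tilde\gamma\leq\beta'$. The bound also holds for $\beta'=\infty$, where $F_n=\sup_v\Theta(v)$ and $\cA$ may be infinite.

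\section{Connectivity of the TAP landscape}\label{sec3}

Let $\hat\mu_m$ be the empirical measure of the coordinates of $m$, and let $\mu_t$ be the law of $M_t$. For a probability measure $\mu$ on $[-1,1]$ with second moment $q$, and for $m\in[-1,1]^N$, set
$$
V(\mu)=\int\Lambda(q,a)\mu(da)-\frac12\int_q^1t\zeta\gamma\,dt,\qquad\Psi(m)=h(m)+V(\hat\mu_m).
$$
This is the generalized TAP free energy of Chen, Panchenko and Subag \cite{CPS}, with the order parameter frozen at $\gamma$. The functional $V$ is continuous, so $\Psi$ has a modulus of continuity independent of $N$. Note that $\Psi(0)=P$ and that $\Psi=h$ on $\Sigma_N$. Define
$$
b(t)=\E\,\partial_{xx}\Phi(t,X_t),\qquad\cE(t)=\int_0^t\zeta b\,\Gamma'ds,\qquad\cE_*=\sup_{t\in I}\cE(t).
$$
In case (P), define also
$$
\tau(t)=\beta^2(t-\Gamma(t)),\qquad S(t)=\frac12\int_t^\infty(1-\Gamma(s))\tau'(s)ds.
$$
By Proposition \ref{pde}, $S$ is finite, and $\tau$ vanishes on $[0,\bq]$ and increases strictly afterwards. It\^o's formula shows that $\E\Lambda(t,M_t)=\E(\Phi(t,X_t)-M_tX_t)$ has derivative $-\zeta(b+\gamma\Gamma/2)$. For $t\geq\bq$ in case (P), we have $b=\beta(1-\Gamma)$ and $\Lambda(\Gamma(t),\cdot)=\Lambda(t,\cdot)+\beta(t-\Gamma(t))/2$. Differentiation in $t$ now gives
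\begin{equation}\label{ideal}
\cE(t)+V(\mu_t)=\begin{cases}P,&t\leq\bq,\\ P-(S(0)-S(t))/\beta,&t>\bq.\end{cases}
\end{equation}
In particular, $\cE_*=P$ in case (Z), and $\beta\cE_*+S(0)=\beta P$ in case (P).

Let $d$ be the $1$-Wasserstein distance. A pair $(t,m)$ with $m\in[-1,1]^N$ is called \emph{$\eta$-typical} if
$$
d(\hat\mu_m,\mu_t)\leq\eta\quad\mbox{and}\quad h(m)\geq\cE(t)-\eta.
$$
Our goal in this section is the following.

\begin{theorem}\label{curve}
For every $\eta>0$ there are $\eta'>0$ and $K$ such that the following holds w.o.p. If $m\in[-1,1]^N$ satisfies $|\|m\|^2-\bq|\leq\eta'$ and $\Psi(m)\geq P-\eta'$, then $(0,0)$ is joined to $(\bq,m)$ by a polygonal line in $[0,\bq]\times[-1,1]^N$ that has at most $K$ edges and consists of $\eta$-typical pairs.
\end{theorem}

The proof uses two lemmas. The first identifies the empirical measure of a near maximizer; related perturbations of Guerra's bound are used in \cite{AL}. Part $(ii)$ of each lemma is needed only in Section \ref{sec6}.

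\begin{lemma}\label{rigid}
$(i)$ For every $\eta>0$ there is $c>0$ such that, w.o.p., $(\|m\|^2\wedge\bq,m)$ is $\eta$-typical whenever $\Psi(m)\geq P-c$.

$(ii)$ In case {\rm(P)}, let $r>\bq$ and $\tau=\tau(r)$, and let $y\sim N(0,\tau\,{\rm Id})$ be independent of $H$. For all $\eta,K>0$ there is $c>0$ such that, w.o.p.,
$$
\E_y\,1_{\{\|y\|\leq K\}}\exp N\sup_{m:\,d(\hat\mu_m,\mu_r)\geq\eta}\Bigl(\beta\Psi(m)-\beta P+\la y,m\ra-\frac\tau2\Bigr)\leq e^{-cN}.
$$
\end{lemma}

\begin{proof}
In part $(i)$ set $\tau=0$. Fix a probability measure $\mu$ on $[-1,1]$ with second moment $q$. Assume that $\mu\notin\{\mu_t:t\leq\bq\}$ in part $(i)$, and that $\mu\neq\mu_r$ in part $(ii)$. For continuous $f$ and $\lambda\geq0$, let
$$
F=\frac1{\beta N}\log\E_y\exp\beta N\max_{\|m\|^2=q}\Bigl(\Psi(m)+\lambda\int fd\hat\mu_m+\frac{\la y,m\ra-\tau/2}\beta\Bigr).
$$
When $\tau=0$, this is simply the maximum. We claim that for suitable $f$, $\lambda$ and $c_1>0$ independent of $N$,
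\begin{equation}\label{strict}
\E F\leq P+\lambda\int fd\mu-c_1.
\end{equation}
Apply Guerra's bound with $\ell=q$, $\tilde\gamma=\gamma$ and $\beta'=\infty$. If $\tau>0$, include a last level with $t_{n-1}=t_n$ and $\gamma_n=\beta$, at which $y$ is integrated. Dropping the constraint $\|m\|^2=q$ in $\phi(0)$, we get
$$
\E F\leq\cP_\gamma^q\varphi-\frac12\int_0^1t\zeta\gamma\,dt,
$$
where, for a standard Gaussian variable $g$,
$$
\varphi(x)=\frac1\beta\log\E\exp\beta\max_a\Bigl(\Lambda(q,a)-\frac\tau{2\beta}+\lambda f(a)+a\Bigl(x+\frac{\sqrt\tau g}\beta\Bigr)\Bigr).
$$

Suppose that $\tau=0$ or $q\geq\bq$, and let $\rho=q+\tau/\beta^2$. Then $\Lambda(q,\cdot)-\tau/(2\beta)=\Lambda(\rho,\cdot)$ and $\gamma=\beta$ on $[q,\rho)$. Lemma \ref{pert} on $[0,\rho]$ gives $\E F\leq P+\lambda\int fd\mu_\rho+o(\lambda)$. Now $\mu\neq\mu_\rho$. Otherwise $q=\Gamma(\rho)$ and so $\tau(\rho)=\tau$, which gives $\rho\leq\bq$ in part $(i)$ and $\rho=r$ in part $(ii)$. Thus \eqref{strict} holds if $\int fd\mu>\int fd\mu_\rho$ and $\lambda$ is small.

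Suppose next that $\tau>0$ and $q<\bq$, and take $\lambda=0$. The two identities of \cite[Lemma 2]{AC}, for the diffusion started from $(q,x)$, give
$$
\beta-\partial_{xx}\Phi(q,x)-\beta\,\partial_x\Phi(q,x)^2=\int_q^1(\beta-\gamma(t))\E\,\partial_{xx}\Phi(t,X_t)^2dt>0.
$$
So $k=e^{\beta\Phi(q,\cdot)}$ satisfies $k''<\beta^2k$, whence $\E k(x+\sqrt\tau g/\beta)<e^{\tau/2}k(x)$. This says that $\varphi<\Phi(q,\cdot)$ everywhere. The drifts in \eqref{control} are uniformly bounded, so $\cP^q_\gamma\varphi<\Phi(0,0)$. This proves \eqref{strict}.

If $\hat\mu_m$ is close to $\mu$, then $m$ is close to a point of $[-1,1]^N$ of squared norm $q$: move it towards $0$ or towards $\sgn m$. By \eqref{strict} and the concentration of $F$, the bound in $(ii)$ therefore holds when the supremum is restricted to $\hat\mu_m$ in a small neighborhood of $\mu$. In part $(i)$ we find likewise that $\Psi<P-c$ on such a neighborhood. Compactness now proves $(ii)$. It also shows that $\Psi(m)\geq P-c$ forces $\hat\mu_m$ to be as close as we wish to some $\mu_t$ with $t\leq\bq$. Then $\|m\|^2$ is close to $t$, and \eqref{ideal} gives the lower bound on $h(m)$.
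\end{proof}

For a probability measure $\pi$ on $[-1,1]^N$ with mean $m$, put
$$
\omega(\pi)=\iint\la v-m,v'-m\ra^2\pi(dv)\pi(dv').
$$
For all $y\in\R^N$ and $t\in\R$ we have $\int\la v-m,y\ra^2d\pi\leq\omega(\pi)^{1/2}\|y\|^2$ and
\begin{equation}\label{hoeff}
\iint(\la v,v'\ra-t)^2\pi(dv)\pi(dv')=(\|m\|^2-t)^2+2\int\la v-m,m\ra^2d\pi+\omega(\pi).
\end{equation}
The next lemma is a form of the uniform concentration principle of Subag \cite{Sub2} and of \cite{CPS}. We write $\Ent$ for the Shannon entropy.

\begin{lemma}\label{bary}
For every $\eps>0$ there is $\eta>0$ such that, w.o.p., the following hold for every $\pi$ with mean $m$ and $\omega(\pi)\leq\eta$.
\begin{itemize}
\item[$(i)$] If $\pi$ is carried by $\mathbb S:=\{v\in[-1,1]^N:\|v\|^2=\bq\}$, then $\int\Psi d\pi\leq\Psi(m)+\eps$.
\item[$(ii)$] In case {\rm(P)}, if $\pi$ is carried by $\Sigma_N$, then $\int hd\pi+\Ent(\pi)/(\beta N)\leq\Psi(m)+\eps$.
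\end{itemize}
\end{lemma}

\begin{proof}
In part $(i)$, let $q'=\bq$ and $\beta'=\infty$, let $v$ range over $\mathbb S$, and omit all entropy terms. In part $(ii)$, let $q'=1$ and $\beta'=\beta$, and let $v$ range over $\Sigma_N$. Here $o(1)$ tends to zero with $\eta$ for fixed $\eps$, uniformly in large $N$.

Fix $a\in\eta^{1/2}\mathbb Z^N\cap[-1,1]^N$ with $q:=\|a\|^2\leq q'$. Let $B_a$ be the set of $v$ with $|\la v-a,a\ra|\leq\eta^{1/8}\|a\|$. For $v\in B_a$, projecting and rescaling $v-a$ gives a vector $u(v)$ with
$$
\la u(v),a\ra=0,\qquad\|u(v)\|^2=q'-q,\qquad\|u(v)-(v-a)\|\leq C\eta^{1/16}.
$$
On $a^\perp$, the process $H_a(u)=H(a+u)-H(a)-\nabla H(a)\cdot u$ has covariance $N\tilde\xi(\la u,u'\ra)$, where $\tilde\xi(R)=\xi(q+R)-\xi(q)-\xi'(q)R$ is convex and at most $CR^2$. By Dini's theorem we can choose $x_i$, bounded in terms of $\eps$, with $\Phi(q,x_i)-a_ix_i\leq\Lambda(q,a_i)+\eps/4$. Put $J=\int_q^{q'}\zeta\gamma\,dt$ and $y=x+Ja$, and define
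$$
F_a=\sup_{\pi'}\Bigl[\frac1N\int\Bigl(H_a(u(v))+\sum_i\Lambda(q',v_i)+y\cdot(v-a)\Bigr)\pi'(dv)+\frac{\Ent(\pi')}{\beta'N}\Bigr].
$$
The supremum is over probability measures on $B_a$ with $\iint\la u(v),u(v')\ra^2d\pi'd\pi'\leq\eta^{1/9}$. We discard $a$ if there are none.

To estimate $\E F_a$, drop the constraint on $\pi'$ and use Guerra's bound with $\tilde\gamma=\gamma(q+\cdot)$. In $\phi(0)$, replacing $z\cdot u(v)$ by $z\cdot(v-a)$ costs $o(1)N$, because $\E\|X^u_\ell\|$ is bounded in \eqref{control}. Then let the coordinates of $v$ vary freely in $[-1,1]$, or in $\{-1,1\}$ in part $(ii)$. Coordinate $i$ contributes the value of the control problem on $[q,q']$ with terminal function $z\mapsto\Phi(q',z+y_i)-a_i(z+y_i)$. Shifting the control by the constant $a_i$ shows that this value is
$$
\Phi(q,y_i-Ja_i)-a_iy_i+\frac J2a_i^2=\Phi(q,x_i)-a_ix_i-\frac J2a_i^2.
$$
The correction term in Guerra's bound is $-\frac12\int_q^{q'}(t-q)\zeta\gamma\,dt$. Therefore
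\begin{equation}\label{Fa}
\E F_a\leq\frac1N\sum_i\Lambda(q,a_i)-\frac12\int_q^{q'}t\zeta\gamma\,dt+\frac\eps4+o(1).
\end{equation}
Now $F_a$ is a supremum of Gaussian variables of variance at most $C\eta^{1/9}/N$, and there are at most $(3\eta^{-1/2})^N$ points $a$. So if $\eta$ is small, then w.o.p.\ $F_a\leq\E F_a+\eps/4$ for all $a$.

Given $\pi$, obtain $a$ by rounding the coordinates of $m$ towards zero. Chebyshev's inequality gives $\pi(B_a)\geq1-C\eta^{1/4}$. Hence $\pi'=\pi(\cdot|B_a)$ is admissible in $F_a$, its mean is within $o(1)$ of $a$, and in part $(ii)$ $\Ent(\pi)\leq\Ent(\pi')+o(1)N$. Thus the linear terms $\nabla H(a)\cdot u(v)$ and $y\cdot(v-a)$ have $\pi'$-integrals $o(1)N$. By \eqref{Fa}, the left side of the asserted inequality is at most $\Psi(a)+\eps/2+o(1)=\Psi(m)+\eps/2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
The case $\bq=0$ is trivial, so let $\bq>0$. Fix $\eps>0$ and an integer $k_0>4/\eps^2$. Write
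$$
H=\sqrt{1-s}\,H_0+\sqrt s\,H_1,
$$
where $H_0,H_1$ are independent copies of $H$. Take $s>0$ so small that w.o.p.\ $|H-H_0|\leq\eps N/4$ on $[-1,1]^N$. Let $\Psi_0$ be the function $\Psi$ built from $H_0$. Call $v\in\mathbb S$ \emph{attached} if there are points $0=m_0,m_1,\ldots,m_{k_0+1}=v$ in $[-1,1]^N$ with
$$
\|m_{k+1}-m_k\|\leq\eps\quad\mbox{and}\quad\Psi_0(m_k)\geq P-\eps\quad\mbox{for all }k.
$$
Let $B$ be the set of $v\in\mathbb S$ that are not attached and have $\Psi_0(v)>P-\eps/2$. This set is relatively open and depends only on $H_0$. Let $\E_1$ be the expectation in $H_1$. We claim that for small $\lambda>0$, w.o.p.\ in $H_0$,
\begin{equation}\label{claim}
\E_1\sup_B\Psi\leq P-\lambda^2.
\end{equation}
Below, $o(\cdot)$ refers to $\lambda\downarrow0$ with $\eps,k_0,s$ fixed, and it is uniform in $N$.

Apply Lemma \ref{pert} with $r=\bq$, $f=0$ and $\psi(t)=t$. Since $\Gamma(t)=t$ on $[0,\bq)$, the function $\tilde\gamma(t)=\gamma(t)+\lambda t$ satisfies
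\begin{equation}\label{flat}
\cP^{\bq}_{\tilde\gamma}\Phi(\bq,\cdot)-\frac12\int_0^{\bq}t\zeta\tilde\gamma\,dt-\frac12\int_{\bq}^1t\zeta\gamma\,dt\leq P+o(\lambda).
\end{equation}
Replace $\tilde\gamma$ by a positive nondecreasing step function that still satisfies \eqref{flat} and whose jumps in each interval $I_k=((k-1)\bq/k_0,k\bq/k_0)$, $1\leq k\leq k_0$, add up to at least $\lambda\bq/(2k_0)$. On $\mathbb S$, write $N\Psi=w+\sqrt sH_1$, where $w$ depends only on $H_0$, and put
$$
F(H_0)=\cP^{\bq}_{\tilde\gamma}\Bigl[z\mapsto\max_{v\in\mathbb S}\bigl(w(v)+\sqrt s\,z\cdot v\bigr)\Bigr].
$$
The mean of $F(H_0)$ is the value at $\theta=1-s$ of the interpolation for $\max_{\mathbb S}N\Psi_0$. Guerra's bound on $[0,1-s]$, \eqref{flat} and concentration show that w.o.p.
\begin{equation}\label{FH}
\frac1NF(H_0)\leq P+\frac s2\int_0^{\bq}t\zeta\tilde\gamma\,dt+o(\lambda).
\end{equation}

Fix $H_0$ for which \eqref{FH} holds and for which Lemma \ref{bary}$(i)$ holds with $\eps/2$. Suppose that \eqref{claim} fails. Then $\E_1\max_{\cA}\Psi>P-\lambda^2$ for some finite $\cA\subset B$. Apply Lemma \ref{sum} to $\cA$ with weights $w$, $H'=\sqrt sH_1$, $\tilde\xi=s\xi$ and $\beta'$ large. We have $\phi(1)\geq N(P-\lambda^2)$ and $\phi(0)\leq F(H_0)+N\lambda^2$. By \eqref{FH}, there is $\theta$ with
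$$
\sum_j(\gamma_{j+1}-\gamma_j)\E_{Q_\theta}\Delta(\la v,v^j\ra,t_j)=o(\lambda).
$$
So each $I_k$ contains a point $t_{j(k)}$ at which $\E_{Q_\theta}\Delta=o(1)$. As $\xi$ is strictly convex,
$$
\E_{Q_\theta}\bigl(\la v,v^{j(k)}\ra-t_{j(k)}\bigr)^2=o(1).
$$
Let $\pi_k$ be the conditional law of $v$ given $\cF_{j(k)}$ under $Q_\theta$, and let $m_k$ be its mean. Put $m_0=0$ and $m_{k_0+1}=v$. By \eqref{hoeff}, the quantities $\omega(\pi_k)$, $\|m_k\|^2-t_{j(k)}$ and $\la v-m_k,m_k\ra$ are $o(1)$ in $L^1(Q_\theta)$. So is $\la m_{k+1}-m_k,m_k\ra$, which is a conditional expectation of the last one. Hence, with $Q_\theta$-probability $1-o(1)$, all $\omega(\pi_k)$ are $o(1)$ and
$$
\|m_{k+1}-m_k\|^2\leq2/k_0+o(1)\leq\eps^2,\qquad0\leq k\leq k_0.
$$
Each $\pi_k$ is carried by $B$, so Lemma \ref{bary} gives $\Psi_0(m_k)\geq P-\eps$. Thus some point of $B$ is attached. This contradiction proves \eqref{claim}.

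By \eqref{claim} and concentration in $H_1$, w.o.p.\ no $v\in\mathbb S$ with $\Psi(v)\geq P-\lambda^2/2$ belongs to $B$. For small $\lambda$ such a point has $\Psi_0(v)>P-\eps/2$, so it is attached. If $\eta'$ is small, any $m$ as in the theorem is within $\eps$ of such a point. We obtain a chain from $0$ to $m$ with $k_0+2$ steps of length at most $\eps$, on which $\Psi\geq P-2\eps$. Give each point $m'$ of the chain the time $\|m'\|^2\wedge\bq$, append $(\bq,m)$, and interpolate linearly. If $\eps$ is small in terms of $\eta$, all the resulting pairs are $\eta$-typical by Lemma \ref{rigid}$(i)$ and continuity.
\end{proof}

\section{Ascent from a typical pair}\label{sec4}

We now map typical pairs to $\Sigma_N$ in a nearly continuous way. We use the convention $\sgn0=1$.

\begin{theorem}\label{ascent}
For every $\kappa>0$ there are $\eta,c,C>0$ and $T\in I$, with $1-\Gamma(T)\leq\kappa^2$ and with $T>\bq$ in case {\rm(P)}, such that w.o.p.\ $H$ has the following property. On an auxiliary probability space there are random vectors $Y(t,m)$ and events $\Omega(t,m)$, indexed by $t\in I\cup\{1\}$ and $m\in[-1,1]^N$, such that $Y(t,m)=m$ for $t\geq T$ and, with $\hs=\hs(t,m)=\sgn Y(t,m)$:
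\begin{itemize}
\item[$(i)$] With probability at least $1-e^{-cN}$, $\|Y(t,m)-Y(t',m')\|\leq\kappa$ whenever $|t-t'|+\|m-m'\|\leq N^{-C}$.
\item[$(ii)$] If $(t,m)$ is $\eta$-typical, then $\Omega(t,m)$ has probability at least $1-e^{-cN}$, and on this event $\|\hs-Y(t,m)\|\leq2\kappa$ and $h(\hs)\geq\cE_*-\kappa$.
\item[$(iii)$] In case {\rm(P)}, if $(t,m)$ is $\eta$-typical, $\sigma\in\Sigma_N$ and $\|y\|\leq1+\tau(T)$, then
$$
\p\bigl(\Omega(t,m),\,\hs=\sigma\bigr)\leq e^{-N(S(t)-\kappa)},\qquad\p\bigl(\Omega(t,m),\,\la y,\hs-m\ra<-\kappa\bigr)\leq e^{-cN}.
$$
\end{itemize}
\end{theorem}

The construction follows the Hessian ascent of Subag \cite{Sub} and its Ising versions \cite{JSS,DLSS}, in which free probability is used to control the covariance of a step. We use a polynomial in the Hessian, for which the estimates are easily made uniform in the starting point.

Let $\tr$ denote the trace divided by $N$, and fix $L\geq1$. Given $\|m\|\leq2$ and a diagonal matrix $D\geq0$, put $A=\nabla^2H(m)$, $\bar\zeta=\zeta(\|m\|^2)$ and $\rho=\bar\zeta\tr D^2$. Define
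$$
U_{-1}=0,\qquad U_0=D,\qquad U_{j+1}=D\bigl(AU_j-\bar\zeta(\tr D)U_{j-1}\bigr),
$$
$$
\alpha=(1+\rho+\cdots+\rho^L)^{-1/2},\qquad U=U(m,D)=\alpha(U_0+\cdots+U_L).
$$

\begin{lemma}\label{free}
For all $L,K$ and $\eps>0$, the following holds w.o.p. For all $\|m\|\leq2$ and all diagonal $D$ with entries in $[0,K]$, each of the numbers
$$
\frac1N\sum_i|(UU^\top)_{ii}-D_{ii}^2|,\qquad|\tr U-\alpha\tr D|,\qquad|\tr U^\top AU-2(1-\alpha^2)\tr D|
$$
is at most $\eps$.
\end{lemma}

\begin{proof}
The first number is the maximum of $\tr U^\top D'U-\tr D'D^2$ over diagonal matrices $D'$ with entries $\pm1$. First let $m,D,D'$ be deterministic. Up to a matrix of rank two, $A$ is $\bar\zeta^{1/2}$ times a GOE matrix with off-diagonal variance $1/N$. Pass to a subsequence along which $\bar\zeta$ and the joint empirical law of $(D,D')$ converge. By asymptotic freeness \cite[Theorem 5.4.5]{AGZ}, the three traces converge in probability to their values for $A=\bar\zeta^{1/2}\mathbf s$, where $\mathbf s$ is a standard semicircular element that is free from the algebra $\mathcal D$ generated by $D,D'$.

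These values can be computed on the space $\bigoplus_{j\geq0}L^2(\mathcal D)^{\otimes(j+1)}$, where the trace is the vector state of $1\in L^2(\mathcal D)$. The algebra $\mathcal D$ multiplies the first factor, and
$$
\mathbf s(d_0\otimes\cdots\otimes d_j)=1\otimes d_0\otimes\cdots\otimes d_j+(\tr d_0)\,d_1\otimes\cdots\otimes d_j,
$$
with no second term when $j=0$. By induction, $U_j1=\bar\zeta^{j/2}D^{\otimes(j+1)}$. Hence $\tr U_j=0$ for $j\geq1$, and
$$
\tr U_i^*D'U_j=1_{\{i=j\}}\rho^j\tr D'D^2,\qquad\tr U_i^*AU_j=1_{\{|i-j|=1\}}\rho^{\max(i,j)}\tr D.
$$
Summation gives the asserted values. Since the sequence was arbitrary, the errors tend to zero in probability uniformly over deterministic $m,D,D'$.

On the set of matrices of operator norm at most $C(\xi)$, the three traces are $CN^{-1/2}$-Lipschitz functions of $A$ for the Frobenius norm. Extend them to all symmetric matrices with the same Lipschitz constant. The covariance operator of the Gaussian matrix $A$ has norm at most $C/N$. So the extensions deviate from their medians by $\eps/4$ with probability at most $2e^{-cN^2}$. We may therefore take a union bound over all $D'$ and over nets of size $e^{O(N)}$ for $m$ in $\|\cdot\|$ and for $D$ in operator norm. The bound on the third derivative of $h$ makes $m\mapsto A$ Lipschitz in operator norm, which extends the estimates from the nets to all $m$ and $D$.
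\end{proof}

\begin{proof}[Proof of Theorem \ref{ascent}]
Choose $T$ so that $(1+T)(1-\Gamma(T))^{1/2}$, $\cE_*-\cE(T)$ and, in case (P), $S(T)$ are at most $\kappa'$, where $\kappa'$ is sufficiently small in terms of $\kappa,\xi,\beta$. This is possible by Proposition \ref{pde}. Then choose $L$ with $\int_0^T\zeta b\,dt\leq\kappa'L$.

For $t\leq T$, define $\chi(t,\cdot)$ by $\chi(t,\partial_x\Phi(t,x))=\partial_{xx}\Phi(t,x)$ on $(-1,1)$, and by zero elsewhere. Since $|\partial_x((\partial_{xx}\Phi)^2)|\leq C\partial_{xx}\Phi$, this is well defined and $\chi(t,\cdot)^2$ is Lipschitz on $(-1,1)$. It tends to zero at $\pm1$, because $\partial_{xx}\Phi$ is integrable in $x$. Thus $\chi$ is bounded and continuous on $[0,T]\times\R$, and it is $1/2$-H\"older in space. By the Yamada-Watanabe theorem, uniqueness holds for the equation
\begin{equation}\label{Meq}
dM_t=\zeta(t)^{1/2}\chi(t,M_t)dW_t.
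\end{equation}

Let $\delta=T/n$ and $t_k=k\delta$. Let $\chi_k\geq0$ be a compactly supported piecewise linear function that is uniformly within $\delta$ of $\chi(t_k,\cdot)$. Let $g_0,\ldots,g_{n-1}$ be independent standard Gaussian vectors in $\R^N$. Given $(t,m)$, let $\delta_k$ be the integral of $\zeta$ over $[t_k,t_{k+1}]\cap[t,\infty)$, and define
\begin{equation}\label{scheme}
m_0=m,\qquad m_{k+1}=m_k+\sqrt{\delta_k}\,u_k,\qquad u_k=U(m_k,D_k)g_k,\qquad Y(t,m)=m_n.
\end{equation}
Here $D_k$ is diagonal with entries $\chi_k(m_{k,i})$. If $\|m_k\|>2$, the first argument of $U$ is replaced by $2m_k/\|m_k\|$. The matrices $U$ then have bounded operator norm. When all $\|g_k\|\leq2$, each step is Lipschitz in $m_k$ with constant $O(\sqrt N)$ and $1/2$-H\"older in $t$. Since $n$ is fixed, $(i)$ follows.

Let $\alpha_k,\rho_k,A_k$ be the values of $\alpha,\rho,A$ at step $k$. For fixed $\delta$, write $\approx$ for an equality that holds within any prescribed tolerance with probability at least $1-e^{-cN}$, uniformly in $(t,m)$. Condition on $g_0,\ldots,g_{k-1}$. Lemma \ref{free} and the concentration of Gaussian linear and quadratic forms give
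\begin{equation}\label{lln}
\|u_k\|^2\approx\tr D_k^2,\qquad\la u_k,g_k\ra\approx\alpha_k\tr D_k,\qquad\la u_k,A_ku_k\ra\approx2(1-\alpha_k^2)\tr D_k.
\end{equation}
They also give $\la u_k,a\ra\approx0$ for each vector $a$ of bounded norm that is determined by $g_0,\ldots,g_{k-1}$. We use this for $\nabla H(m_k)$, for $m_j$ with $j\leq k$, and for $g_j$ with $j<k$. Next, for Lipschitz $f$ the average $\int fd\hat\mu_{m_{k+1}}$ concentrates around its conditional mean, which involves only the diagonal of $UU^\top$. Second moments are bounded, so finitely many $f$ suffice to control $d$. By Lemma \ref{free} and induction, $d(\hat\mu_{m_k},\nu_k)\approx0$, where $\nu_k$ is the law at step $k$ of the scalar Euler scheme
$$
x_{k+1}=x_k+\sqrt{\delta_k}\,\chi_k(x_k)z_k,\qquad x_0\sim\hat\mu_m,
$$
driven by standard Gaussian variables $z_k$. Let $\Omega(t,m)$ be the event that all these approximations hold, with a tolerance that is sufficiently small in terms of $\delta$.

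Now let $(t,m)$ be $\eta$-typical, and let $o(1)$ refer to $\delta,\eta\to0$ with $T$ and $L$ fixed. The Euler schemes are tight. Along any sequence on which $t$ converges, their limit points solve \eqref{Meq} with initial law $\mu_t$; see \cite[Chapter 11]{SV}. By uniqueness, $d(\nu_k,\mu_{t\vee t_k})=o(1)$ uniformly in $t$ and $k$. Together with \eqref{lln}, this shows that on $\Omega(t,m)$
$$
\|m_k\|^2=\Gamma(t\vee t_k)+o(1),\qquad\|Y-m_k\|^2=\Gamma(t\vee T)-\Gamma(t\vee t_k)+o(1).
$$
When $\delta_k>0$, it also gives $\tr D_k=b(t_k)+o(1)$ and $\rho_k=\Gamma'(t_k)+o(1)$. For $\rho\leq1$ we have $0\leq\alpha^2-(1-\rho)\leq1/L$. Since $\Gamma'\leq1$, Taylor's formula and \eqref{lln} yield
$$
h(Y)=h(m)+\sum_k\delta_k(1-\alpha_k^2)\tr D_k+o(1)\geq\cE(t\vee T)-\kappa'-o(1).
$$
Moreover, $\|\hs-Y\|^2=\E(1-|M_{t\vee T}|)^2+o(1)\leq1-\Gamma(T)+o(1)$. So for small $\delta$ and $\eta$,
\begin{equation}\label{round}
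\|\hs-Y\|\leq2\kappa'/(1+T).
\end{equation}
This proves $(ii)$.

The variable $\la y,Y-m\ra$ is a sum of $n$ conditionally centered Gaussian variables of variance $O(1/N)$. With \eqref{round} and $\tau(T)\leq\beta^2T$, this gives the second bound in $(iii)$. For the first bound, let $\lambda_k=(\delta_k\tau'(t_k))^{1/2}$. Add to the definition of $\Omega(t,m)$ the condition $\|\sum_k\lambda_kg_k\|\leq2\beta\sqrt T$, which fails with exponentially small probability. For $a\in\R^N$, put
$$
\Xi(a)=\sum_k\Bigl(\lambda_k\la a-m_k,g_k\ra-\frac{\lambda_k^2}2\|a-m_k\|^2\Bigr).
$$
For fixed $\sigma$, successive conditioning gives $\E e^{N\Xi(\sigma)}=1$. On $\Omega(t,m)$, the quantity $\la Y-m_k,g_k\ra$ equals $\sqrt{\delta_k}\,\alpha_k\tr D_k$ up to an error that vanishes with the tolerance. If $\lambda_k>0$, then $t_k\geq\bq$, and so
$$
\alpha_k\tr D_k\geq(1-\Gamma'(t_k))^{1/2}b(t_k)-o(1)=\tau'(t_k)^{1/2}(1-\Gamma(t_k))-o(1).
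$$
Hence
$$
\Xi(Y)\geq\frac12\sum_k\delta_k\tau'(t_k)(1-\Gamma(t_k))-o(1)\geq S(t)-\kappa'-o(1).
$$
By \eqref{round}, $|\Xi(\hs)-\Xi(Y)|\leq C(\beta)\kappa'$. Therefore $\Xi(\sigma)\geq S(t)-\kappa$ on $\Omega(t,m)\cap\{\hs=\sigma\}$, and Markov's inequality completes the proof.
\end{proof}

\section{Connectivity of the near ground states}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $(ii)$, so that we are in case (Z). Given $\kappa>0$, take $\eta$ from Theorem \ref{ascent} and then $\eta'$ from Theorem \ref{curve}. By Theorem \ref{pf}, w.o.p.\ every $\sigma\in\cL(\eta'/2)$ has $\Psi(\sigma)=h(\sigma)\geq P-\eta'$. For two such points $\sigma,\sigma'$, we get a polygonal line of $\eta$-typical pairs from $(1,\sigma)$ through $(0,0)$ to $(1,\sigma')$. Mark $O(N^C)$ points on it at spacing at most $N^{-C}$. With positive probability, the event in Theorem \ref{ascent}$(i)$ occurs together with $\Omega(t,m)$ for all marked points. The corresponding configurations $\hs(t,m)$ lead from $\sigma$ to $\sigma'$ in steps of length at most $5\kappa$, and they satisfy $h\geq P-\kappa$. Join consecutive ones by shortest paths in $\Sigma_N$. On the resulting path, $h\geq P-\kappa-5C(\xi)\kappa$. Since $\kappa$ is arbitrary, $(iii)$ follows.

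Assume $(iii)$, and let $\sigma$ be a ground state. As $H$ is even, for every $\delta>0$ there is w.o.p.\ a path from $\sigma$ to $-\sigma$ in $\cL(\delta)$. Along this path the overlap with $\sigma$ goes from $1$ to $-1$ in steps of size $2/N$. This gives $(i)$.

That $(i)$ implies $(ii)$ is the argument of \cite[Section 5]{CGPR}, which we recall. Suppose that $\Gamma(q)\neq q$ for some $q\in(0,1)$. We use the two-replica Guerra-Talagrand bound at zero temperature \cite{CHL,CGPR}, with order parameter $\gamma/2$ on $[0,q)$ and $\gamma$ on $[q,1)$. It states that for every real $\lambda$,
$$
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\E\max_{|\la\sigma,\sigma'\ra-q|\leq\delta}\bigl(h(\sigma)+h(\sigma')\bigr)\leq\Pi(\lambda)-\lambda q-\int_0^1t\zeta\gamma\,dt,
$$
where
$$
\Pi(\lambda)=\sup_{u,u'}\E\Bigl[\max_{a,a'=\pm1}\bigl(aX_1^u+a'X_1^{u'}+\lambda aa'\bigr)-\frac12\int_0^1\zeta\gamma(u^2+u'^2)dt\Bigr].
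$$
The two processes are as in \eqref{control}. They share the control and the Brownian motion on $[0,q]$, and their Brownian increments are independent afterwards. The proof of Lemma \ref{pert}, applied to each process, gives $\Pi(\lambda)\leq2\Phi(0,0)+\lambda\E M_1M_1'+o(\lambda)$. Here $M'$ is the copy of $M$ driven by the second Brownian motion, so $\E M_1M_1'=\Gamma(q)$. The bound is thus at most $2P+\lambda(\Gamma(q)-q)+o(\lambda)$, which is less than $2P$ for a suitable $\lambda$. By concentration, the model has an overlap gap.

For the SK model, $(ii)$ holds because $d\gamma$ has support $[0,1)$ \cite{HBC,OAsupp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alg}]
By Proposition \ref{few}, there is $\eps'>0$ with $|\cL(2\eps')|\leq e^{\eps N/2}$ w.o.p. Let $\eta\leq\eps'$ correspond to $\eps'$ in Theorem \ref{main}$(iii)$. Run \eqref{scheme} from $(0,0)$ with $\kappa=\eta/2$. This takes polynomially many operations and uses finitely many constants that depend only on $\xi$ and $\eps$. It gives w.o.p.\ a point $\hs\in\cL(\eta)$. Now use breadth-first search to list the component of $\hs$ in the set $\{\sigma:h(\sigma)\geq h(\hs)-\eps'\}$, and stop if more than $e^{\eps N/2}$ points are found. This set lies between $\cL(\eps')$ and $\cL(2\eps')$. So w.o.p.\ the search is completed and its output contains $\cL(\eta)$. Comparing energies identifies the ground states and $\cL(\eta)$.
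\end{proof}

\section{Bottlenecks at positive temperature}\label{sec6}

In this section we are in case (P), and $G=G_\beta$. To reach a spin configuration from the sphere $\mathbb S$ we use Eldan's stochastic localization \cite{Eld}. Let $\nu$ be a probability measure on $\Sigma_N$. Sample $\sigma$ from $\nu$ and put $y(\tau)=\tau\sigma+B_\tau$, where $B$ is an independent standard Brownian motion in $\R^N$. The law of $y(\tau)$ has density
$$
L_\tau(y)=\sum_{\sigma'}\nu(\sigma')e^{y\cdot\sigma'-N\tau/2}
$$
with respect to $N(0,\tau\,{\rm Id})$. Given the path of $y$ up to time $\tau$, the law of $\sigma$ is $\nu_\tau(\sigma')=\nu(\sigma')e^{y(\tau)\cdot\sigma'-N\tau/2}/L_\tau(y(\tau))$. Its mean $m(\tau)$ is a martingale. It\^o's formula gives the standard identities
\begin{equation}\label{sl}
\frac d{d\tau}\E\|m(\tau)\|^2=N\E\,\omega(\nu_\tau),\qquad\log L_\tau(y(\tau))=\int_0^\tau m\cdot d\tilde B+\frac N2\int_0^\tau\|m\|^2ds,
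\end{equation}
where $\tilde B_\tau=y(\tau)-\int_0^\tau m\,ds$ is a Brownian motion. The next lemma says that $m(\tau)$ is typical for every $\nu$ whose density with respect to $G$ is not too large.

\begin{lemma}\label{loc}
Let $T>\bq$ and $\eta>0$. There are $c>0$ and a partition $\bq=r_0<r_1<\cdots<r_n=T$ of mesh at most $\eta$ such that the following holds w.o.p. For every probability measure $\nu\leq e^{cN}G$ there are times $\tau_1,\ldots,\tau_n$ such that, with $y_j=y(\tau_j)$ and $m_j=m(\tau_j)$, the following statements hold together with probability at least $0.9$:
\begin{itemize}
\item[$(i)$] $(r_j,m_j)$ is $\eta$-typical and $\|y_j\|\leq1+\tau(T)$ for $1\leq j\leq n$;
\item[$(ii)$] $\|m_{j+1}-m_j\|\leq\eta$ for $1\leq j<n$, and $\|\sigma-m_n\|^2\leq1-\Gamma(T)+\eta$;
\item[$(iii)$] $J_j:=\la y_j,m_j\ra-\tau_j/2-N^{-1}\log L_{\tau_j}(y_j)\geq S(0)-S(r_j)-\eta$ for $1\leq j\leq n$.
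\end{itemize}
\end{lemma}

\begin{proof}
Take a partition of small mesh $\delta$. Constants $C$ depend only on $\beta$ and $T$. We write $o(1)$ for a term that tends to zero in probability as $N\to\infty$, uniformly in $\nu$. By \eqref{sl}, $\int_0^\infty\E\omega(\nu_\tau)d\tau\leq1/N$. So we can choose $\tau_j\in[\tau(r_j),\tau(r_j)+N^{-1/2}]$ with $\E\omega(\nu_{\tau_j})\leq N^{-1/2}$. Then $\la\sigma-m_j,m_j\ra$, $\la m_{j+1}-m_j,m_j\ra$ and $\la\sigma-m_j,y_j\ra$ are $o(1)$. Also $\|y_j\|^2=\tau_j^2+\tau_j+o(1)$ and $\la y_j,\sigma\ra=\tau_j+o(1)$. Hence $\la y_j,m_j\ra=\tau_j+o(1)$.

W.o.p.\ we have $\log Z_\beta\geq N(\beta P-c)$. The formula for $\nu_\tau$ and the bound $\nu\leq e^{cN}G$ then give
$$
\frac1N\Ent(\nu_{\tau_j})+\beta\int h\,d\nu_{\tau_j}\geq\beta P-J_j-2c.
$$
By Lemma \ref{bary}$(ii)$, with probability tending to one,
\begin{equation}\label{key}
\beta\Psi(m_j)\geq\beta P-J_j-3c.
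\end{equation}
This can be rewritten as
$$
L_{\tau_j}(y_j)\leq\exp N\bigl(\beta\Psi(m_j)-\beta P+\la y_j,m_j\ra-\tau_j/2+3c\bigr).
$$
Recall that $L_{\tau_j}$ is the density of $y_j$. On $\{\|y\|\leq1+\tau(T)\}$, the Gaussian densities with variances $\tau_j$ and $\tau(r_j)$ differ by a factor $e^{o(N)}$. By Lemma \ref{rigid}$(ii)$, the probability that $y_j$ lies in this set, that \eqref{key} holds, and that $d(\hat\mu_{m_j},\mu_{r_j})\geq\delta$ is therefore at most $e^{(3c-c')N+o(N)}$. Here $c'>0$ does not depend on $c$. Take $c=\min(\delta,c'/4)$. Then $d(\hat\mu_{m_j},\mu_{r_j})\leq\delta$ for all $j$ with probability tending to one.

It follows that $|\|m_j\|^2-\Gamma(r_j)|\leq2\delta$ and $\|m_{j+1}-m_j\|^2\leq5\delta+o(1)$. This gives $(ii)$ for small $\delta$. By the martingale property, $\E\|m(\tau)-m_j\|^2\leq6\delta$ for $\tau\in[\tau_j,\tau_{j+1}]$ and large $N$. Let $r(\cdot)$ be the inverse of $\tau(\cdot)$ on $[\bq,\infty)$. Since $\tau_1\leq C\delta$,
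$$
\E\int_0^{\tau_n}\bigl|\|m(s)\|^2-\Gamma(r(s))\bigr|ds\leq C\sqrt\delta.
$$
Now use \eqref{sl}, Markov's inequality and the identity $S(0)-S(r_j)=\frac12\int_0^{\tau(r_j)}(1-\Gamma(r(s)))ds$. With probability at least $0.95$, we obtain $|J_j-S(0)+S(r_j)|\leq C\sqrt\delta$ for all $j$. This gives $(iii)$. Combined with \eqref{key} and \eqref{ideal}, it also gives
$$
h(m_j)\geq\cE(r_j)+V(\mu_{r_j})-V(\hat\mu_{m_j})-C\sqrt\delta,
$$
which completes the proof of $(i)$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
We begin with $(i)$. Since $G_\beta\leq e^{C|\beta-\beta'|N}G_{\beta'}$, the statement at $\beta$ with constants $(\eps/2,c)$ implies the statement in a neighborhood of $\beta$ with constants $(\eps,c/2)$. By compactness it is enough to treat a fixed $\beta$. The case $\beta=0$ follows from the isoperimetric inequality on the cube, so let $\beta>0$.

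Let $\kappa$ be small in terms of $\eps$ and $\beta$. Take $T,\eta$ from Theorem \ref{ascent} and then $\eta'$ from Theorem \ref{curve}. Apply Lemma \ref{loc} with this $T$ and with a tolerance that is small in terms of $\kappa,T,\eta,\eta'$, and let $c$ be the resulting constant. Fix $H$ for which the conclusions of these three results hold and $\log Z_\beta\leq N(\beta P+\kappa)$. Suppose that $A$ violates $(i)$. Let $D$ be the set of configurations within distance $5\kappa$ of $\partial A$. As $h$ is Lipschitz and balls of radius $5\kappa$ contain $e^{o_\kappa(1)N}$ configurations, we have $G(D)\leq e^{-\eps N/2}$. Let $D'=D\cap\{h\geq\cE_*-\kappa\}$. Since $\beta P=\beta\cE_*+S(0)$,
\begin{equation}\label{count}
|D'|\leq\exp N\bigl(S(0)+(\beta+1)\kappa-\eps/2\bigr).
\end{equation}

Run the localization for $\nu=G(\cdot|A)$, independently of the ascent, and let $\Omega_0$ be the event in Lemma \ref{loc}. On $\Omega_0$, the point $m_1$ satisfies the hypotheses of Theorem \ref{curve}, by \eqref{ideal}. So there is a polygonal line of $\eta$-typical pairs that leads from $(0,0)$ to $(\bq,m_1)$ and then through $(r_1,m_1),\ldots,(r_n,m_n)$. We choose it measurably, and mark a fixed polynomial number of equally spaced points on each edge, at spacing at most $N^{-C}$. We claim that for each marked point $(t,m)$,
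\begin{equation}\label{avoid}
\p\bigl(\Omega_0,\ \Omega(t,m),\ \hs(t,m)\in D\bigr)\ \mbox{ is exponentially small.}
\end{equation}
On $\Omega(t,m)$ we may replace $D$ by $D'$. If $t\leq r_1$, then $S(t)\geq S(0)-\kappa$, and \eqref{avoid} follows from Theorem \ref{ascent}$(iii)$ and \eqref{count}.

Otherwise $(t,m)$ lies on an edge that ends at some $(r_j,m_j)$. Then $S(t)\geq S(r_j)$, and $|\la y_j,m-m_j\ra|\leq\kappa$ on $\Omega_0$. Condition on the localization and apply both bounds in Theorem \ref{ascent}$(iii)$. Up to an exponentially small term, the probability in \eqref{avoid} is at most
$$
\sum_{\sigma'\in D'}e^{-N(S(r_j)-\kappa)}\,\p\bigl(\Omega_0,\ \la y_j,\sigma'-m\ra\geq-\kappa\bigr).
$$
For fixed $\sigma'$, the variable $e^{y_j\cdot\sigma'-N\tau_j/2}/L_{\tau_j}(y_j)$ has mean one. On the event in the last display it is at least $e^{N(J_j-2\kappa)}\geq e^{N(S(0)-S(r_j)-3\kappa)}$. So the sum is at most $|D'|e^{-N(S(0)-4\kappa)}$. By \eqref{count}, this proves \eqref{avoid} when $(\beta+5)\kappa<\eps/2$.

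By a union bound, the following holds with probability at least $0.8$. The configurations $\hs(t,m)$ at the marked points all avoid $D$, consecutive ones are within distance $5\kappa$, and the last one, $\sgn m_n$, is within $4\kappa$ of $\sigma\in A$. If a configuration is outside $D$, the ball of radius $5\kappa$ around it lies entirely in $A$ or entirely in $A^c$. So all these configurations lie in $A$, and $\p(\hs(0,0)\in A)\geq0.8$. The same argument with $\nu=G(\cdot|A^c)$ gives $\p(\hs(0,0)\in A^c)\geq0.8$. The law of $\hs(0,0)$ does not depend on $\nu$, so this is a contradiction. This proves $(i)$.

\smallskip

We deduce $(ii)$ by standard Markov chain arguments, for which we refer to \cite{LP}. Write $K=K_\beta$ and $Q(A,A')=\sum_{\sigma\in A,\sigma'\in A'}G(\sigma)K(\sigma,\sigma')$, and let $\varphi=e^{-\eps N/5}$. For neighbors, $K(\sigma,\sigma')\geq e^{-C\sqrt N}$. So $(i)$, applied with $\eps/6$, provides $s=e^{-cN}$ such that $Q(A,A^c)>\varphi$ whenever $G(A),G(A^c)\geq s$.

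Call $A$ \emph{poor} if $Q(A,A^c)\leq\varphi G(A)$. Let $A_0$, possibly empty, be maximal among poor sets of measure at most $s$, and let $R=A_0^c$. Every nonempty $A\subset R$ with $G(A)\leq1/2$ satisfies $Q(A,R\setminus A)>\varphi G(A)$. Otherwise $A_0\cup A$ would be poor, hence of measure less than $s$, contrary to maximality. By Cheeger's inequality, the chain watched only on $R$, which is lazy and reversible for $G(\cdot|R)$, has spectral gap at least $\varphi^2/2$.

Let $\theta$ be the time of the $k$-th return to $R$, where $k=\lceil N^2\varphi^{-2}\rceil$. Since $\min G\geq e^{-CN}$, from any $\sigma\in R$ the law of the chain at time $\theta$ is within $s+e^{-N}$ of $G$. The same is then true at time $\theta+n$. Kac's formula gives $\sum_{\sigma\in R}G(\sigma)\E_\sigma\theta=k$. Every lazy kernel satisfies $\|K^{j+1}(\sigma,\cdot)-K^j(\sigma,\cdot)\|_{\rm TV}\leq Cj^{-1/2}$. Conditioning on the chain up to time $\theta$, we see that the laws at times $n$ and $\theta+n$ differ by at most $Cn^{-1/2}\E_\sigma\theta$. Hence the sum in $(ii)$ is at most $2s+e^{-N}+Ckn^{-1/2}$. This is exponentially small, because $n\geq\varphi^{-5}$.

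\smallskip

The last step is the usual annealing argument, as in \cite{HMRW}. Let $\beta_k=k\beta/N$. Then $G_{\beta_{k-1}}\leq CG_{\beta_k}$, so $(ii)$ gives $\|G_{\beta_{k-1}}K_{\beta_k}^n-G_{\beta_k}\|_{\rm TV}\leq Ce^{-cN}$. Markov kernels contract total variation, so the total error in $(iii)$ is at most $CNe^{-cN}$. Decreasing $c$ finishes the proof.
\end{proof}

\end{document}
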